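\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{embthm}{Embedding Theorem}
\newtheorem*{kurthm}{Kuratowski Theorem for Hyperbolic Groups}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\fr}{fr}
\newcommand{\w}{\underline{w}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bd}{\partial}

\title{Embedding Line Patterns in Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cap off each word of a rigid multiword in a free group with a one-holed torus. We show that the resulting group embeds quasi-isometrically in a hyperbolic group $G$ if and only if its boundary embeds topologically in the boundary of $G$.

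This yields a Kuratowski theorem for hyperbolic groups, with a single obstruction. A one-ended hyperbolic group has non-planar boundary if and only if it contains a quasi-isometrically embedded copy of $\langle a,b,c,x,y\mid b^2a^2c^2abc=[x,y]\rangle$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-abelian free group of finite rank, with Cayley tree $T$. A \emph{multiword} $\w=\{w_1,\dots,w_r\}$ is a list of cyclically reduced words that generate pairwise non-conjugate maximal cyclic subgroups. The axes in $T$ of their conjugates are the \emph{lines} of a \emph{line pattern}. Gluing together the two ends of every line turns $\bd T$ into the \emph{decomposition space} $\D$.

Cashen \cite{Cas} showed that the cut points and cut pairs of $\D$ encode the splittings of $F$ relative to $\w$, and that $\w$ is virtually geometric exactly when $\D$ is planar. The pieces of his decomposition are surfaces and \emph{rigid} multiwords, those for which no set of at most two points disconnects $\D$.

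Our purpose is to decide when a rigid line pattern can be found inside an arbitrary hyperbolic group. We attach to $\w$ a group and a continuum.

\begin{definition}
The \emph{capped group} of $\w$ is
\[M_{\w}=\langle F,x_1,y_1,\dots,x_r,y_r\mid w_i=[x_i,y_i]\text{ for }1\le i\le r\rangle.\]
The \emph{skeleton} $S_{\w}$ is obtained from $\bd T$ by joining the two ends of each line by an arc, with the arcs disjoint and their diameters tending to zero.
\end{definition}

Collapsing the arcs of $S_{\w}$ gives $\D$. The group $M_{\w}$ is hyperbolic \cite{BF}, and it is one-ended when $\w$ is rigid \cite{Wil}.

\begin{embthm}[Theorem \ref{thm:main}]
For a rigid multiword $\w$ and a hyperbolic group $G$, the following are equivalent:
\begin{enumerate}
\item $M_{\w}$ embeds quasi-isometrically in $G$.
\item $\bd M_{\w}$ embeds topologically in $\bd G$.
\item $S_{\w}$ embeds topologically in $\bd G$.
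\end{enumerate}
\end{embthm}

Nothing is assumed about the topological embeddings, or about the torsion, splittings, or dimension of $G$. In particular, (1) depends only on the homeomorphism type of $\bd G$. This fails if $M_{\w}$ is replaced by a general hyperbolic group: Bourdon's groups \cite{Bou} all have Menger curve boundary, and conformal dimension obstructs quasi-isometric embeddings among them.

\subsection{Planarity}
The first word shown not to be virtually geometric was Manning's word $b^2a^2c^2abc$ \cite{Man}, whose Whitehead graph is $K_{3,3}$. Its capped group is
\[M=\langle a,b,c,x,y\mid b^2a^2c^2abc=[x,y]\rangle.\]
This one example accounts for every failure of planarity among one-ended hyperbolic groups.

\begin{kurthm}[Theorem \ref{thm:kur}]
The boundary of a one-ended hyperbolic group $G$ embeds in the 2--sphere if and only if $M$ does not embed quasi-isometrically in $G$.
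\end{kurthm}

Combined with known uniformization theorems, this makes $M$ the only obstruction to being virtually Kleinian, for one-ended hyperbolic groups that are cubulated or have no 2--torsion (Corollary \ref{cor:klein}).

Our embeddings are not homomorphisms, and we do not know whether $G$ must contain a subgroup resembling $M$.

\subsection{Outline of the Construction}
In Section \ref{sec:self} we replace an arbitrary embedding of the skeleton by a self-similar one. Each point of $\bd T$ is approached by as many disjoint arcs as the nearby cuts of the pattern allow. Recurrence of the $G$--action lets us reroute these arcs into a small translate of a larger piece of the skeleton.

In Section \ref{sec:thread} we show that copies of the skeleton can be threaded onto quasi-arcs with uniform constants. In Section \ref{sec:emb} we do this recursively, following the Bass--Serre tree of $M_{\w}$, and check that the result is a quasi-isometric embedding. In Section \ref{sec:planar} we splice translates of one non-planar graph to build the skeleton of Manning's word.

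\subsection{Bonk--Kleiner, Claytor, and Earlier Embeddings}
Our model is the theorem of Bonk and Kleiner \cite{BK} that a hyperbolic group is virtually free exactly when it contains no quasi-isometrically embedded hyperbolic plane. They straighten a single arc by a method of Tukia \cite{Tuk}. We use the refinements of that method by Mackay \cite{Mac} and Mackay and Sisto \cite{MS}.

Claytor's theorem \cite{Cla} supplies a non-planar graph in a non-planar boundary. Kapovich and Kleiner \cite{KK} used it in classifying one-dimensional boundaries. For free groups, the link between planarity and 3--manifolds goes back to Otal \cite{Ota}.

Cashen and Martin \cite{CMar} compare the quasi-isometry and boundary homeomorphism classifications of groups with two-ended splittings, and Ha\"issinsky and Luo \cite{HL} study this question for Kleinian groups. Those results concern equivalences, where source and target share one decomposition. Here the target is arbitrary. The idea that surface pieces absorb metric mismatches appears in \cite{BN,CMar}. Lemmas \ref{lem:rigid} and \ref{lem:simple} are variants of arguments of Cashen and Macura \cite{CMac}, and Lemma \ref{lem:laminar} is the usual uncrossing of thin cuts, as in \cite{DD}.

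\section{Preliminaries}

\subsection{Lines and the Skeleton}
From now on $\w$ is rigid and $S=S_{\w}$. Choose a basis of $F$ for which the Whitehead graph is connected without cut vertices. Distinct lines have no common end, and there is a bound $m_0$ on the length of their overlap.

For an oriented edge $e$ of $T$, the \emph{shadow} $\Sh(e)\subset\bd T$ is the set of ends toward which $e$ points. An edge is \emph{outward} if it points away from the identity vertex, and its \emph{depth} is the distance from the identity to its terminal vertex. For a clopen set $U\subset\bd T$, let $\delta U$ be the finite set of lines with exactly one end in $U$. The Whitehead graph over every finite subtree is connected without cut vertices \cite{Man}, so:
\begin{equation}\label{eq:conn}
\text{if }\emptyset\ne U\cap\Sh(e)\ne\Sh(e),\text{ some line of }\delta U\text{ has both ends in }\Sh(e).
\end{equation}

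As a set, $S$ is the disjoint union of $\bd T$ and a copy of each line, so $F$ acts on it. Let $S(e)$ be the set of points of $S$ that lie over the closed half of $T\cup\bd T$ beyond the midpoint of $e$. Each line is open in $S$, and the sets $S(e)$ with $\xi\in\Sh(e)$ form a neighborhood basis at $\xi$. By \eqref{eq:conn} they are connected, so $S$ and the $S(e)$ are Peano continua. The frontier of $S(e)$ consists of one \emph{midpoint} on each line through $e$.

For a clopen $U$ contained in the shadow of an outward edge, the \emph{cell} $C(U)$ is the union of the lines with both ends in $U$ and the sets $S(e)$ with $\Sh(e)\subset U$. It is a compact neighborhood of $U$ whose frontier $\fr C(U)$ consists of one midpoint on each line of $\delta U$. Cells of nested sets are nested, and cells of disjoint sets are disjoint.

\subsection{Boundaries}
Unless we say otherwise, $G$ is a one-ended hyperbolic group and $Z=\bd G$ carries a visual metric $d$. A \emph{$C$--quasi-similarity} is a map that multiplies all distances by a common ratio, up to a factor $C$. We write $h^+$ and $h^-$ for the attracting and repelling points of a loxodromic element $h$. We use the following standard facts.

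\begin{itemize}
\item $Z$ is a Peano continuum without cut points \cite{BM,Bow,Swa}, so each point has arbitrarily small neighborhoods that are Peano continua. It is doubling and linearly connected \cite{BK}.
\item Elements of $G$ are bi-Lipschitz, and change cross-ratios by a uniformly bounded factor.
\item There is a $C$ such that for $x\in Z$ and $r\le\diam Z$, some $g\in G$ is a $C$--quasi-similarity of ratio $1/r$ on $B(x,2r)$, with $gB(x,tr)\supset B(gx,t/C)$ for $t\le1$. We say $g$ \emph{expands} $B(x,r)$.
\item For each $\xi\in Z$ there are $h_n\in G$ and $z\ne\zeta$ such that $h_n\xi\to z$, $h_n\to\zeta$ locally uniformly off $\xi$, and $h_n^{-1}\to\xi$ locally uniformly off $\zeta$.
\item For a non-elementary subgroup, the pairs $(h^+,h^-)$ are dense among pairs of points of its limit set.
\end{itemize}
If $Z$ is not a circle then arcs are nowhere dense in $Z$, since $G$ acts minimally.

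\begin{lemma}\label{lem:dist}
Let $K\subset N\subset Z$, with $K$ compact and $N$ open. The elements $g\in G$ with $\diam gN\le\frac14\diam Z$ restrict to uniform quasi-similarities of $K$.
\end{lemma}
\begin{proof}
Choose $z$ with $d(gz,gN)\ge\frac14\diam Z$, so $z\notin N$. The cross-ratio of $x,y,y'\in K$ with $z$ shows that $g$ changes $d(x,y)/d(x,y')$ by a bounded factor.
\end{proof}

\begin{lemma}\label{lem:girdle}
Let $h$ be loxodromic and let $E$ be a component of $Z\setminus\{h^\pm\}$. Some power of $h$ preserves $E$. Every neighborhood of $h^+$ contains the closure of an open set $O\ni h^+$ and a compact, path connected set $A$ with $E\cap\bd O\subset A\subset E$.
\end{lemma}
\begin{proof}
Take an open $O_0\ni h^+$ whose closure misses $h^-$. There are no cut points, so every component accumulates at both $h^\pm$ and meets the compact set $\bd O_0$. Hence there are finitely many components. Enclose the compact set $E\cap\bd O_0$ in a compact, path connected $A_0\subset E$. Apply to $(O_0,A_0)$ a large power of $h$ that preserves $E$.
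\end{proof}

We call $(O,A)$ a \emph{girdle}. Since $h^+\notin A$, there are any number of girdles whose sets $A$ are disjoint.

\subsection{Arcs}

\begin{theorem}[$k$--Arc Theorem, see \cite{Why}]\label{thm:menger}
Let $P$ and $Q$ be disjoint closed subsets of a compact, locally connected metric space. If no set of fewer than $k$ points meets every path from $P$ to $Q$, then there are $k$ disjoint arcs from $P$ to $Q$.
\end{theorem}

The theorem applies to any finite union of Peano continua in $Z$.

An arc $\alpha$ is a \emph{$\lambda$--quasi-arc} if $\diam\alpha[x,y]\le\lambda d(x,y)$ for all $x,y\in\alpha$. An arc $\alpha'$ \emph{$\epsilon$--follows} $\alpha$ if there is a map $\pi\colon\alpha'\to\alpha$, taking ends to ends, such that each $\alpha'[x,y]$ lies within $\epsilon$ of $\alpha[\pi x,\pi y]$.

\begin{theorem}[Straightening, {\cite{Mac}, \cite[Section 2]{MS}}]\label{thm:straight}
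For each $\lambda_0$ there are $\lambda$ and $\sigma_0>0$ with the following property. Suppose an arc $\alpha\subset Z$ is a concatenation of subarcs $A_1,A_2,A_3$, where $A_1$ and $A_3$ are $\lambda_0$--quasi-arcs or points, at distance at least $2\epsilon$. Then there is an arc $\alpha'$ with the same ends such that:
\begin{enumerate}
\item $\alpha'$ $\epsilon$--follows $\alpha$;
\item $\alpha'$ contains the subarcs of $\alpha$ that start at an end and stay more than $2\epsilon$ from $A_2$;
\item $\diam\alpha'[x,y]\le\lambda d(x,y)$ whenever $d(x,y)\le\sigma_0\epsilon$.
\end{enumerate}
\end{theorem}

\section{Self-similar Embeddings of the Skeleton}\label{sec:self}

\subsection{Finite Cuts}
For a geodesic segment $\sigma$ of $T$, let $A(\sigma)$ be the set of points of $\bd T$ that project to interior vertices of $\sigma$.

\begin{lemma}\label{lem:rigid}\leavevmode
\begin{enumerate}
\item Every proper, non-empty clopen $U\subset\bd T$ has $|\delta U|\ge3$.
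\item There is an $L$ with the following property. Let $\chi\colon A(\sigma)\to\{0,1\}$ be locally constant, and suppose it agrees at the two ends of every line with both ends in $A(\sigma)$. Then $\chi$ is constant on the points that project at least $L$ from the ends of $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lines of $\delta U$ give a set of points that disconnects $\D$, which proves (1).

In (2), $\chi$ is constant on the shadow of each edge leaving the interior of $\sigma$, by \eqref{eq:conn}. If no $L$ works, then $\chi$ can take different values on two such shadows, based at equal or adjacent vertices arbitrarily far from the ends of $\sigma$. Translate and pass to a limit. This gives a bi-infinite geodesic $\gamma$ and a non-constant, locally constant function on $\bd T\setminus\bd\gamma$ that agrees at the ends of lines. So the image of $\bd\gamma$ disconnects $\D$, a contradiction.
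\end{proof}

\begin{lemma}\label{lem:points}
Let $X\subset S$ be finite and let $O$ be a union of components of $S\setminus X$. There is a clopen $U\subset\bd T$ with $U\setminus X=O\cap\bd T$ and $|\delta U|\le|X|$.
\end{lemma}
\begin{proof}
The indicator function of $O$ is locally constant on $\bd T\setminus X$, and agrees at the ends of each line whose closure misses $X$. For $x\in X\cap\bd T$, apply Lemma \ref{lem:rigid} to segments far out on a ray to $x$. The function is constant on a punctured neighborhood of $x$, so it extends continuously to $\bd T$. Closures of lines are disjoint, so at most $|X|$ of them meet $X$.
\end{proof}

\begin{corollary}\label{cor:K4}
$S$ contains a copy of $K_4$.
\end{corollary}
\begin{proof}
By Lemmas \ref{lem:rigid} and \ref{lem:points}, two points of $S$ cannot separate two other points of $\bd T$. Theorem \ref{thm:menger} joins two disjoint sets $S(e)$ and $S(e')$ by three disjoint arcs, so $S$ contains a theta graph. Its vertices $u$ and $v$ are in $\bd T$. At most one of its edges is a line, so two edges have interior points in $\bd T$. These points are connected in $S\setminus\{u,v\}$. Hence some arc joins the interiors of two different edges and otherwise misses the graph.
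\end{proof}

For $\xi\in\bd T$, let $k(\xi)$ be the lower limit of $|\delta U|$ as the clopen neighborhood $U$ shrinks to $\xi$. It is at most the maximum valence $k_0$ of the Whitehead graph. Choose an outward edge $e_\xi$ toward $\xi$ such that $|\delta U|\ge k(\xi)$ whenever $\xi\in U\subset\Sh(e_\xi)$. Such a $U$ is \emph{tight at $\xi$} if equality holds.

For a non-empty clopen $U$ contained in an outward shadow, let $e_U$ be the deepest outward edge with $U\subset\Sh(e_U)$. Call $U$ \emph{$m$--simple} if it is a union of shadows of edges $m$ steps beyond $e_U$. The pairs $(U,e_U)$ with $U$ $m$--simple fall into finitely many $F$--orbits.

\begin{lemma}\label{lem:simple}
There is an $m$ such that every tight set is $m$--simple.
\end{lemma}
\begin{proof}
Let $U$ be tight at $\xi$. Suppose its indicator function $\chi$ is non-constant on $\Sh(e')$, with $e'$ far beyond $e_U$. The lines of $\delta U$ have at most $2k_0$ ends, so between $e_U$ and $e'$ there is a long segment to which none of these ends project. By Lemma \ref{lem:rigid}, there is a subsegment $\sigma$, longer than $m_0$, such that $\chi$ takes a constant value $c$ on $A(\sigma)$. Let $e$ be an outward edge of $\sigma$.

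Define $U_1$ by changing $\chi$ to $c$ on $\Sh(e)$, and $U_2$ by changing $\chi$ to $c$ off $\Sh(e)$. Both sets are proper and non-empty, because $\chi$ is non-constant on both sides of $e$. A line is in $\delta U$ exactly when it is in just one of $\delta U_1$ and $\delta U_2$. A line in both must contain $\sigma$, and there is at most one such line. So
\[|\delta U_1|+|\delta U_2|\le|\delta U|+2.\]
By Lemma \ref{lem:rigid}, both terms on the left are smaller than $|\delta U|$.

If $c=0$ then $U=U_1\sqcup U_2$. If $c=1$ then $U\subset U_1\subset\Sh(e_U)$. In either case some $U_i$ contains $\xi$ and lies in $\Sh(e_\xi)$, contradicting tightness.
\end{proof}

Two sets \emph{cross} if they are neither nested nor disjoint.

\begin{lemma}\label{lem:laminar}
There is a family $\mathcal F$ of pairwise non-crossing $m$--simple sets that contains, for each $\xi$, arbitrarily small sets tight at $\xi$.
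\end{lemma}
\begin{proof}
Call $V$ \emph{thin} if it is $m$--simple and cannot be partitioned into two clopen sets with smaller $|\delta|$. Tight sets are thin. Let $\mathcal F_0=\emptyset$, and let $\mathcal F_k\supset\mathcal F_{k-1}$ be a maximal non-crossing family of thin sets with $|\delta V|\le k$. Put $\mathcal F=\mathcal F_{k_0}$.

Let $k=k(\xi)$. Suppose there is an outward edge $e$ toward $\xi$, beyond $e_\xi$, such that no member of $\mathcal F_k$ inside $\Sh(e)$ contains $\xi$. Take a very small set $U$ tight at $\xi$. If $V\in\mathcal F_k$ crosses $U$ then $e_V$ is within $m$ steps of $e_U$. So there are boundedly many such $V$, and each lies in $\Sh(e)$ and misses $\xi$. Counting lines gives
\begin{align*}
|\delta(U\cup V)|+|\delta(U\cap V)|&\le|\delta U|+|\delta V|,\\
|\delta(U\setminus V)|+|\delta(V\setminus U)|&\le|\delta U|+|\delta V|.
\end{align*}
Since $V$ is thin, one of $U\cup V$ and $U\setminus V$ is tight at $\xi$. That set does not cross $V$, nor any set that crosses neither $U$ nor $V$.

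After boundedly many repetitions we have a tight set in $\Sh(e)$ that crosses no member of $\mathcal F_k$. By maximality it belongs to $\mathcal F_k$, a contradiction.
\end{proof}

\subsection{Rerouting Arcs into a Translate}
The next lemma assumes nothing about the metric behavior of the arcs.

\begin{lemma}[Linking Lemma]\label{lem:link}
Let $\beta_1,\dots,\beta_k\subset Z$ be arcs from points $a_i$ to $\xi$, disjoint except at $\xi$. There is an open set $N\ni\xi$ with the following property. Let $p_i,q_i\in\beta_i\setminus\{\xi\}$ with $\beta_i[q_i,\xi]\subset N$, and let $B$ be a neighborhood of $\xi$. Then there are $g\in G$ and disjoint arcs $\gamma_i$ from $p_i$ to $gq_i$ such that:
\begin{enumerate}
\item $gN\subset B$, and $g$ is $\frac12$--Lipschitz on $N$;
\item $\gamma_i\subset B\cup\bigcup_j\beta_j[p_j,\xi]$;
\item $\gamma_i\cap gN\subset\bigcup_j g\beta_j[a_j,q_j]$.
\end{enumerate}
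Moreover, the set in (2) contains arcs from the $p_i$ to the attracting point of a loxodromic element, disjoint except at that point.
\end{lemma}
\begin{proof}
Take $h_n$, $z$, and $\zeta$ for $\xi$, as in Section 2.2. Choose $k$ open balls about $z$, with different radii, whose closures miss $\zeta$. Cover the frontier of each ball by the interiors of finitely many small Peano continua, called \emph{patches}. Arrange that patches miss $z$ and $\zeta$, and that patches of different balls are disjoint.

Fix one ball and one index $i$. For large $n$, the arc $h_n\beta_i$ starts outside the ball and ends inside it. Call a subarc \emph{outer} if it misses the ball, and \emph{inner} if it lies in the closure of the ball. Subdivide $h_n\beta_i$ finely and erase repetitions. This gives a sequence of distinct patches such that:
\begin{itemize}
\item an outer subarc joins $h_na_i$ to the first patch;
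\item consecutive patches either meet or are joined by an outer or an inner subarc;
\item an inner subarc joins the last patch to $h_n\xi$.
\end{itemize}
There are finitely many possible sequences of patches and types of subarcs. Pass to a subsequence so that these data, for all balls and all $i$, do not depend on $n$.

Fix a large $n_0$. Choose $N$ so that $h_{n_0}N$ lies in the smallest ball and misses all patches. Given $p_i$, $q_i$, and $B$, take $n$ so large that the arcs $h_n\beta_i[a_i,p_i]$ miss the balls and patches, and $h_n^{-1}$ carries the balls and patches into $B$. Put $g=h_n^{-1}h_{n_0}$. By Lemma \ref{lem:dist}, (1) holds when $n$ is large.

Let $Y$ be the union of all the patches, the chosen outer subarcs for $n$, and the chosen inner subarcs for $n_0$. Truncate the first outer subarcs at $h_np_i$ and the last inner subarcs at $h_{n_0}q_i$. For each ball and each $i$, these pieces contain a path from $h_np_i$ to $h_{n_0}q_i$.

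A set $X$ of fewer than $k$ points misses the patches of some ball. For that ball, a point of $X$ cannot lie on both an inner and an outer subarc, so it obstructs at most one index $i$. Thus some path misses $X$. Apply Theorem \ref{thm:menger} in $Y$, and then apply $h_n^{-1}$. We obtain disjoint arcs $\gamma_i$ from $p_i$ to $gq_{\pi(i)}$, for some permutation $\pi$, that satisfy (2) and (3).

It remains to remove $\pi$. Moving the $p_i$ toward $\xi$ and shrinking $B$, we may assume that $p_i$ comes after $q_i$, that $B\subset N$, and that $B$ misses the arcs $\beta_i[a_i,p_i]$. Let
\[\Gamma=\bigcup_i\bigl(\beta_i[q_i,p_i]\cup\gamma_i\bigr)\subset N.\]
By (1)--(3), $\Gamma$ meets $g\Gamma$ only in the points $gq_i$, and it misses $g^2N$. So $\Gamma\cup g\Gamma\cup g^2\Gamma\cup\cdots$ consists of $k$ disjoint rays converging to $g^+$. This proves the last statement. Following the rays for $k!$ steps and replacing $g$ by $g^{k!}$ makes the permutation trivial and preserves (1)--(3).
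\end{proof}

\subsection{The Uniform Skeleton}

\begin{proposition}\label{prop:self}
If $S$ embeds in $Z$ then there is an embedding $\phi\colon S\to Z$ such that:
\begin{enumerate}
\item The image of each line is locally a quasi-arc.
\item There are a constant $C$ and a finite set of edges with the following property. Each outward edge $e$ is carried into this set by some $f\in F$ for which $\phi f\phi^{-1}$ is a $C$--quasi-similarity on $\phi(S(e))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Regard $S$ as a subset of $Z$. First arrange that each midpoint has a quasi-arc neighborhood in its line. To do so, straighten a short segment about it by Theorem \ref{thm:straight}, erase loops near the ends of the segment, and reparametrize. These changes can be made in disjoint open sets whose diameters tend to zero.

\emph{Step 1: a replacement at each point.} Fix $\xi$ and let $k=k(\xi)$. Take sets $V_n\in\mathcal F$, tight at $\xi$ and shrinking to $\xi$, with $C(V_{n+1})\subset\inte C(V_n)$.

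If fewer than $k$ points met every path in $S$ between the frontiers of these two cells, then Lemma \ref{lem:points} would give $V_{n+1}\subset U\subset V_n$ with $|\delta U|<k$. So $k$ disjoint arcs join the two frontiers. They use all the frontier points, so they lie between the frontiers. They concatenate to arcs $\beta_1,\dots,\beta_k$ ending at $\xi$, and these label the points of each $\fr C(V_n)$.

Pass to a subsequence in which the pairs $(V_n,e_{V_n})$, with their labels, are all $F$--translates of one another. Take $N$ from Lemma \ref{lem:link}, and $n\ge2$ with $C(V_n)\subset N$. Then $U=V_{n+1}$ has the following property, for some $f\in F$:
\begin{quote}
$fU$ belongs to $\mathcal F$ and properly contains $U$. The edge $fe_U$ is outward and has smaller depth than $e_U$, and $C(fU)\subset N$. For every neighborhood $B$ of $\xi\in U$ there is a $g\in G$, $\frac12$--Lipschitz on $N$, with $gN\subset B$. There are disjoint arcs in $C(U)\cup B$ that join each $p\in\fr C(U)$ to $g(fp)$, and that meet $gN$ only within $g(S\setminus\inte C(fU))$.
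\end{quote}
Call a member $U$ of $\mathcal F$ \emph{replaceable} if this holds for some $f$, $N$, and $\xi$. Call the arcs \emph{links}.

\emph{Step 2: finitely many replacements.} Each member of $\mathcal F$ is contained in only finitely many others. So the maximal replaceable sets form a partition $U_1,\dots,U_t$ of $\bd T$, which is finite by compactness. Write $f_j,N_j,\xi_j$ for their data, $C_j=C(U_j)$, and $C_j^*=f_jC_j$. By maximality, each $C_i$ is either contained in $C_j^*$ or disjoint from it.

Choose small, disjoint, closed balls $B_j$ about the $\xi_j$, with $B_j\cap S\subset\inte C_j$, and with $B_i\subset N_j$ whenever $C_i\subset C_j^*$. Take the corresponding elements $g_j$ and links.

Let $C_j'$ be $C_j$ with a collar of length $\frac14$ removed at each frontier point. Let $f_j'\colon C_j'\to C_j^*$ be a homeomorphism that equals $f_j$ outside the collars of length $\frac12$. The set $D=S\setminus\bigcup_j\inte C_j'$ is a finite union of arcs. Define an embedding $\phi_0\colon D\to Z$ by sending the removed collars onto the links and fixing everything else. Put
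\[K_j=\phi_0(D\cap C_j^*)\cup\bigcup_{C_i\subset C_j^*}B_i.\]
This set meets $S\setminus\inte C_j^*$ only in $\fr C_j^*$. Therefore
\begin{equation}\label{eq:osc}
K_j\subset N_j\quad\text{and}\quad g_jK_j\cap\phi_0(D)=\phi_0(\fr C_j').
\end{equation}

Each link begins along a line of $S$ and ends along the $g_j$--image of a line. So the frontier points of all the $C_j$ and $C_j^*$ divide $\phi_0(D)$ into arcs that are quasi-arcs near their ends. Use Theorem \ref{thm:straight} to make each one a quasi-arc without changing it near its ends. For a small enough perturbation, $\phi_0$ remains an embedding and \eqref{eq:osc} still holds.

\emph{Step 3: iteration.} Consider the continuous maps $\psi\colon S\to Z$ that extend $\phi_0$ and send each $C_j'$ into $B_j$. One such map is given by $g_jf_j'$ on $C_j'$. Any such map sends $C_j^*$ into $K_j$. Redefining $\psi$ to be $g_j\psi f_j'$ on each $C_j'$ is a contraction of this space of maps. Let $\phi$ be its fixed point.

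Suppose $\phi(y)=\phi(y')$ with $y\ne y'$. By \eqref{eq:osc}, both points lie in the same $C_j'$, and then $\phi(f_j'y)=\phi(f_j'y')$. Applying $f_j'$ decreases the depth of the deepest edge $e$ for which $S(e)$ contains both points. This cannot continue forever, so $\phi$ is an embedding.

Each point of a line is carried into $D$ by finitely many $f_j'$, which gives (1).

If $e$ is deep enough then $\phi=g_j\phi f_j$ on $S(e)$ for some $j$, and $f_je$ is an outward edge of smaller depth. Repeat until the depth is bounded. The resulting element $g_{j_1}\cdots g_{j_n}$ carries $N_{j_n}$ into $B_{j_1}$. By Lemma \ref{lem:dist} it is a uniform quasi-similarity on $K_{j_n}$, which gives (2).
\end{proof}

\begin{corollary}\label{cor:unif}
For such a $\phi$ there are $C>1$ and $\theta<1$ such that:
\begin{enumerate}
\item If $e'$ is $n$ steps beyond an outward edge $e$, then
\[C^{-n}\le\diam\phi(S(e'))/\diam\phi(S(e))\le C\theta^n.\]
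\item Any $x,y\in\phi(S)$ lie in a continuum in $\phi(S)$ of diameter at most $Cd(x,y)$. The images of closed lines are $C$--quasi-arcs.
\end{enumerate}
\end{corollary}
\begin{proof}
By Proposition \ref{prop:self}, the sets $\phi(S(e))$ have finitely many models. So one step shrinks the diameter by a bounded factor, and some fixed number of steps halves it. This proves (1).

For (2), take the smallest of the sets $S$ and $S(e)$, with $e$ outward, whose image contains $x$ and $y$, and pass to its model. By compactness, either the two points are a definite distance apart, or they lie on one of finitely many compact segments of lines. Those segments are quasi-arcs.
\end{proof}

\section{Threading Skeleta onto Arcs}\label{sec:thread}

\subsection{Splicing}
A \emph{$k$--port} $(Y,\beta,N)$ consists of a compact set $Y\subset Z$, a $k$--od $\beta\subset Y$ with set of ends $P$, and a compact set $N$. A 2--od is an arc. We require that $\beta\setminus P$ be open in $Y$, and that $N$ miss the \emph{remainder} $Y_0=Y\setminus(\beta\setminus P)$.

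A point $z\in\inte N$ is \emph{accessible} if, for each set $X$ of fewer than $k$ points, there are paths in $(\beta\cup N)\setminus X$ from $P$ to every neighborhood of $z$.

\begin{lemma}[Splicing Lemma]\label{lem:splice}
Let $(Y^\pm,\beta^\pm,N^\pm)$ be $k$--ports such that the two sets $R^\pm=\beta^\pm\cup N^\pm$ are disjoint. Let $h$ be loxodromic, with $h^+$ accessible for the first port and $h^-$ accessible for the second. Suppose $P^+\cup P^-$ lies in one component $E$ of $Z\setminus\{h^\pm\}$.

Then for some $n$ we have $h^n(Z\setminus\inte N^-)\subset\inte N^+$, and every neighborhood of $R^+$ contains $k$ disjoint arcs from $P^+$ to $h^nP^-$ that otherwise miss $Y_0^+\cup h^nY_0^-$.
\end{lemma}
\begin{proof}
Take $k$ girdles $(O_j,A_j)$ for $E$ in $\inte N^+$, with the $A_j$ disjoint. Choose $n$ so that $h^nE=E$ and $h^n(Z\setminus\inte N^-)\subset O_j\setminus A_j$ for all $j$. Put $R=R^+\cap h^nR^-$. This set contains the $A_j$.

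A set $X$ of fewer than $k$ points misses some $A_j$. There is a path in $R^+\setminus X$ from $P^+$ to $O_j$. Until it first reaches $\bd O_j$ it stays in $E\cap R$, so it joins $P^+$ to $A_j$ within $R\setminus X$. Similarly, there is a path in $h^nR^-\setminus X$ from $h^nP^-$ to a point near $h^-$. Stopped at $\bd O_j$, it joins $h^nP^-$ to $A_j$ within $R\setminus X$.

The set $R$ meets the two remainders only in $P^+\cup h^nP^-$, and it is an arc near each of these points. Enlarge it slightly to a finite union of Peano continua with the same properties, and apply Theorem \ref{thm:menger}.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose $Z$ is not a circle. Let $(Y,\beta,N)$ and $(Y',\beta',N')$ be 2--ports such that $\inte N$ meets $\beta$, $\inte N'$ meets $\beta'$, and neither $\beta\cup N$ nor $\beta'\cup N'$ is all of $Z$. Then there is a $g\in G$ with $g(Z\setminus\inte N')\subset\inte N$, such that every neighborhood of $\beta\cup N$ contains two disjoint arcs that join the ends of $\beta$ to the ends of $g\beta'$ and otherwise miss $Y_0\cup gY_0'$.
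\end{lemma}
\begin{proof}
We first find accessible points.

\begin{claim}
There is a non-empty open set of points $y\in N$ such that, for every $x\ne y$, some path in $N\setminus\{x\}$ joins $y$ to $\beta$.
\end{claim}

Take an open set $O$ that meets $\beta$, with $\overline O\subset\inte N$. Cover $\bd O$ by connected open subsets $D_1,\dots,D_n$ of $N$, all missing a neighborhood of some point of $\beta\cap O$. Choose disjoint, connected, open sets $G_0,\dots,G_n\subset O$ that meet $\beta$ and miss the $D_j$.

If the claim fails, there are $y_i\in G_i$ and $x_i\ne y_i$ such that the path component $E_i$ of $y_i$ in $N\setminus\{x_i\}$ misses $\beta$. Then $x_i\in G_i$, so $E_i$ misses $G_{i'}$ for $i'\ne i$. Since $x_i$ is not a cut point of $Z$, the set $E_i$ reaches $\bd O$ and contains some $D_j$. Two of these sets, $E_i$ and $E_{i'}$, contain the same $D_j$. Since $x_{i'}\notin E_i$, we have $y_i\in E_i\subset E_{i'}$, a contradiction. This proves the claim.

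A path that reaches $\beta$ can be continued along $\beta$ to one of its ends while avoiding $x$. So each port has a non-empty open set of accessible points.

Translate the second port so that $\beta'\cup N'$ misses $\beta\cup N$, and join $\beta$ to $\beta'$ by an arc. These three arcs form a connected, nowhere dense set. Choose a loxodromic element whose fixed points lie off this set and are accessible for the respective ports. Now apply Lemma \ref{lem:splice}.
\end{proof}

\subsection{Beads}
For the rest of this section, fix $\phi$ as in Proposition \ref{prop:self}. By Corollary \ref{cor:K4}, $Z$ contains a copy of $K_4$.

We consider compact sets $V\subset Z$ with finitely many marked points, called \emph{terminals}. Let $\rho_V(x)$ be the distance from $x$ to the terminals of $V$. Sets $V$ and $V'$ are \emph{$c$--separated} if
\[d(x,x')\ge c\max\{\rho_V(x),\rho_{V'}(x')\}\quad\text{for all }x\in V,\ x'\in V'.\]
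Let $V^\kappa=\bigcup_{x\in V}\overline B(x,\kappa\rho_V(x))$, with the same terminals. If $V$ and $V'$ are $c$--separated, with $c\le1$, then $V^{c/4}$ and $V'^{\,c/4}$ are $\frac c4$--separated.

For each oriented line $\ell$ through the identity, fix a compact segment $\beta_\ell\subset\phi(\ell)$. Fix also a small compact neighborhood $N_\ell$ of an interior point of $\beta_\ell$, such that $(\phi(S),\beta_\ell,N_\ell)$ is a port. Its remainder consists of $\phi(S\setminus\ell)$ and two \emph{tails} in $\phi(\ell)$.

\begin{definition}
A \emph{bead of type $\ell$} is a set $g\phi(S\setminus\ell)$, where $g\in G$ and $\diam g(Z\setminus N_\ell)\le\frac14\diam Z$. Its terminals are $g\phi(\ell^-)$ and $g\phi(\ell^+)$.
\end{definition}

By Lemma \ref{lem:dist}, these elements $g$ are uniform quasi-similarities on the remainder. Corollary \ref{cor:unif} therefore gives one constant $\lambda_0\ge1$, valid for $\phi$ and for all beads, such that:
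\begin{itemize}
\item The images of the tails and of the other lines are $\lambda_0$--quasi-arcs.
\item Let $V$ be the image of a compact subset of $S$ with finite frontier, and take the frontier points as terminals. If $x\in V$, and $x'$ is the image of a point not in the interior of that subset, then
\begin{equation}\label{eq:bt}
\rho_V(x)\le\lambda_0d(x,x').
\end{equation}
\end{itemize}
The second property holds because a continuum joining the two points in $S$ passes through the frontier.

\begin{lemma}\label{lem:insert}
For each $\lambda$ there is a $c>0$ with the following property. Let $\alpha$ be a $\lambda$--quasi-arc from $a^-$ to $a^+$, let $x\in\alpha$, and let $r<\min\{d(x,a^\pm),\frac18\diam Z\}$. For each type there are a bead $K\subset B(x,r)$ of that type, with terminals $t^-$ and $t^+$, and arcs $\alpha^\pm$ from $a^\pm$ to $t^\pm$, such that:
\begin{enumerate}
\item $\alpha^\pm$ is a subarc of $\alpha[a^\pm,x]$ followed by an arc in $B(x,r)$;
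\item $d(t^-,t^+)\ge cr$, and $\alpha^\pm\cap B(t^\pm,cr)$ lies in a subarc of $\alpha^\pm$ that is a $\lambda_0$--quasi-arc;
\item $K$, $\alpha^-$, and $\alpha^+$ are pairwise $c$--separated, where $\alpha^\pm$ has the single terminal $t^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the statement fails for $(\alpha_n,x_n,r_n)$ with $c=1/n$, for some fixed type $\ell$. Let $g_n$ expand $B(x_n,r_n)$. Let $\alpha_n^0$ be the component of $x_n$ in $\alpha_n\cap\overline B(x_n,r_n/2)$. The rest of $\alpha_n$ misses $B(x_n,r_n/2\lambda)$.

The arcs $g_n\alpha_n^0$ are uniform quasi-arcs of definite diameter in a doubling space, so they have uniformly quasisymmetric parametrizations \cite{TV}. After passing to a subsequence, they converge uniformly to an arc $\alpha_\infty$, and $g_nx_n$ converges to an interior point $x_\infty$. Fix an open ball $O$ about $x_\infty$ that lies in $g_nB(x_n,r_n/4\lambda)$ for all large $n$.

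Using Lemma \ref{lem:two} inside $O$, replace a short segment of $\alpha_\infty$ about $x_\infty$ by a translate of $K_4$ with a segment of one edge $ab$ removed. Use the lemma again to replace a segment of the opposite edge $uv$ by a bead of type $\ell$ with its tails. The routes $auvb$ and $avub$ cross the bead in opposite directions. Keep the route with the required direction.

We now have a bead, and two disjoint arcs that join its terminals to the ends of $\alpha_\infty$ and otherwise miss it. The three sets are $c$--separated for some $c>0$. Near the terminals this follows from \eqref{eq:bt}, and elsewhere it follows from compactness.

For large $n$, replace the two surviving subarcs of $\alpha_\infty$ by the corresponding subarcs of $g_n\alpha_n^0$. Connect them to the new pieces by short arcs, and erase the resulting short loops. Apply $g_n^{-1}$ and restore the rest of $\alpha_n$. Since $\alpha_n$ is a $\lambda$--quasi-arc, this gives (1)--(3) with a constant independent of $n$, a contradiction.
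\end{proof}

\subsection{Subdividing Arcs}
The terminals of an arc are now its two ends. An arc $\alpha$ of diameter $D$ is \emph{$\tau$--admissible} if its ends are at least $\tau D$ apart and, for each end $p$, the set $\alpha\cap B(p,\tau D)$ lies in a subarc that is a $\lambda_0$--quasi-arc.

The point of the next proposition is that $\tau$ does not deteriorate, so the construction can be iterated.

\begin{proposition}\label{prop:sub}
There is a $c_1>0$ such that for each $\kappa\in(0,1]$ there are $\tau\in(0,1/\lambda_0]$, $\delta_0\in(0,\frac12)$, and $C_1$ with the following property. Let $\alpha$ be a $\tau$--admissible arc of diameter $D$. Let $0<\delta,\delta'\le\delta_0$, and let $n\ge C_1\log(1/\delta\delta')$. Then the ends of $\alpha$ are joined by a chain
\[\alpha_0,\ K_1,\ \alpha_1,\ \dots,\ K_n,\ \alpha_n,\]
in which consecutive members share a terminal, such that:
\begin{enumerate}
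\item The $\alpha_j$ are $\tau$--admissible arcs, and the $K_j$ are beads of arbitrarily prescribed types and directions.
\item The members are pairwise $c_1$--separated.
\item The sets $\alpha_j^\kappa$ and $K_j^1$ lie in $\alpha^\kappa$.
\item All members have diameter at most $D/2$, and consecutive diameters agree up to a factor $C_1$. The diameters of $\alpha_0$ and $\alpha_n$ are $\delta D$ and $\delta'D$, up to a factor 2.
\item Distinct terminals are at least $c_2D$ apart, where $c_2>0$ depends only on an upper bound for $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\lambda$ from Theorem \ref{thm:straight} for $\lambda_0$, and $c$ from Lemma \ref{lem:insert} for $\lambda$.

\emph{Straighten.} Apply Theorem \ref{thm:straight} with $A_1$ and $A_3$ the end subarcs of diameter $\tau D/4$, and with $\epsilon/D$ small in terms of $\tau$, $\kappa$, and $\lambda_0$. The new arc $\alpha'$ agrees with $\alpha$ within a definite multiple of $D$ of its ends, and it lies in $\alpha^{\kappa/10}$. It satisfies $\diam\alpha'[x,y]\le\lambda d(x,y)$ whenever $d(x,y)\le\sigma$, where $\sigma/D$ is a small constant. Put $\delta_0=\sigma/100D$.

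\emph{Cut.} Cut off end pieces of $\alpha'$ of diameters $\delta D$ and $\delta'D$. Let $\omega=\frac1{100}\min\{\sigma,\rho_\alpha\}$. Repeatedly bisect the rest into subarcs of equal diameter, stopping on each piece once its diameter is at most the minimum of $\omega$ on it. Such a piece has diameter at least $\omega/3$ at each of its points.

Adjacent diameters therefore agree up to a factor that depends only on $\lambda$. Since $Z$ is doubling and $\alpha'$ is a local quasi-arc, there are boundedly many pieces for each dyadic range of values of $\rho_\alpha$. So there are at most $n$ pieces if $C_1$ is large.

To obtain exactly $n+1$ pieces $I_0,\dots,I_n$, cut an interior piece into three, each with at least a third of its diameter. Repeat on the middle one as often as needed, and finish with one bisection if parity requires it. Adjacent diameters still agree up to a factor that depends only on $\lambda$.

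\emph{Insert.} Let $x_j$ be the common end of $I_{j-1}$ and $I_j$. Let
\[r_j=\min\{\diam I_{j-1},\diam I_j\}/R,\]
where $R$ is large in terms of $\lambda$ and $\kappa$. Apply Lemma \ref{lem:insert} to $I_{j-1}\cup I_j$ in $B(x_j,r_j)$, for each $j$. The balls $B(x_j,20\lambda r_j)$ are disjoint, and each meets only the two adjacent pieces. So the changes are independent, and they produce a chain.

The new arcs are admissible with a constant that depends only on $\lambda$, $c$, and $R$. None of these depends on $\tau$, so we take this constant, or $1/\lambda_0$ if that is smaller, as $\tau$. This proves (1). Conditions (4) and (5) follow from the sizes of the pieces and balls.

For (2), let $x$ belong to a member $V$ and let $x'$ belong to another member. Suppose $x\in B(x_j,10\lambda r_j)$. If $x'\in B(x_j,20\lambda r_j)$ then Lemma \ref{lem:insert} applies. If not, then $d(x,x')\ge10\lambda r_j\ge\rho_V(x)/2$.

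Suppose instead that $x$ lies in none of the balls $B(x_j,10\lambda r_j)$. Then $x$ lies on a piece $I_j$, at some distance $t$ from its ends, and $\rho_V(x)\le2t$. The other pieces are at least $t/\lambda$ from $x$, and the balls $B(x_i,r_i)$ are at least $t/2\lambda$ from $x$. So (2) holds, with $c_1$ depending only on $\lambda$ and $c$.

For (3), each interior piece has diameter at most $\rho_\alpha/100$ and lies in $\alpha^{\kappa/10}$. Also $r_j\le\kappa\rho_\alpha(x_j)/100$. This deals with the interior arcs and with everything inside the balls $B(x_j,r_j)$. The remaining points $x$ of $\alpha_0$ lie on $\alpha$ and satisfy $\rho_{\alpha_0}(x)\le\rho_\alpha(x)$. The same holds for $\alpha_n$.
\end{proof}

\section{Quasi-isometric Embeddings}\label{sec:emb}

\subsection{Tiles}
Let $P_i$ be the Cayley tree of $\langle x_i,y_i\rangle$, with edges of length $|w_i|/4$. Embed it in the plane so that the axes of the conjugates of $[x_i,y_i]$ bound the complementary regions. We call these axes lines too.

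The group $M_{\w}$ acts geometrically on a tree of spaces $\mathcal X$ made from copies of $T$ and of the $P_i$. A strip joins each line of a copy of $T$ isometrically to one line of a copy of some $P_i$, and conversely. Choose a root copy of $T$ and a base vertex in it. Every other tree has a \emph{parent line}, which leads toward the root.

Let $s$ be a large multiple of all the $|w_i|$. We define a rooted tree of abstract \emph{tiles}, each with finitely many \emph{terminals}.

\emph{Skeleton tiles.} Consider a copy of $T$ with a base vertex, lying on the parent line $\ell$ if there is one. Identify the copy with $T$, taking the base vertex to the identity. Its tiles are $S\setminus\ell$ and the sets $S(e)\setminus\ell$, for outward edges $e$ whose depth is a multiple of $s$. For the root copy nothing is removed. The terminals of a tile are its frontier points in $S$. These are midpoints or ends of $\ell$.

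The children of a skeleton tile are the skeleton tiles of the next depth inside it, together with the finitely many segments of lines that remain. We call these segments \emph{initial arc tiles}. Their terminals are their ends.

\emph{Arc tiles.} Consider a copy of $P_i$, and put $m=4s/|w_i|$. Let $L_n$ be the set of its vertices at distance $ns$ from the parent line, ordered by the planar embedding. Each vertex of $L_n$ has $3^m$ descendants in $L_{n+1}$.

The parent line is divided into initial arc tiles. To each of their terminals $t$, assign an edge leaving the parent line within distance $|w_i|$ of $t$, injectively and in order. Let $v_n(t)\in L_n$ be the middle descendant of that edge. Split each $v_n(t)$ into a left half and a right half, both with terminal $t$. The unsplit vertices of the $L_n$ and these halves are the remaining arc tiles.

The arc children of the initial tile from $t$ to $t'$ run through $L_1$ from the right half of $v_1(t)$ to the left half of $v_1(t')$. The arc children of a vertex are its descendants at the next level. The arc children of a half are the descendants on its side, including one half of $v_{n+1}(t)$.

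Two consecutive arc children lie on a unique line of $P_i$, and every line other than the parent line arises exactly once in this way. Base the adjoining copy of $T$ at a vertex nearest to the point halfway between the two children. Insert its tile $S\setminus\ell$ between them as a further child, called a \emph{bead tile}. It shares each end of $\ell$, as a terminal, with the neighbor on that side.

Each arc tile has two terminals, which pass to its first and last children. It has at least $3^{m-1}-1$ bead children, and at most a number that depends on $s$. In all cases, each terminal of a tile is a terminal of exactly one child.

Let $\mathcal G$ be the graph whose vertices are the tiles. Join each tile to its children, and join two tiles of the same generation if they share a terminal.

\begin{lemma}\label{lem:graph}
$\mathcal X$ embeds quasi-isometrically in $\mathcal G$.
\end{lemma}
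\begin{proof}
Constants in this proof depend on $s$. Let $\pi\colon\mathcal G\to\mathcal X$ send each tile to its defining vertex, edge, or segment. Parents and children have nearby images.

The two tiles that share a midpoint $t$, $n$ generations after it appears, have images near $v_n(t)$. The two tiles that share an end of $\ell$, $n$ generations after it appears, have images on the two sides of the strip. Both are a distance $ns+O(1)$ from the base vertex, in the direction of that end. So $\pi$ is coarsely Lipschitz.

Define $\psi\colon\mathcal X\to\mathcal G$ as follows. On a copy of $T$, send a point to the deepest skeleton tile passed on the way from the base vertex. On a copy of $P_i$, send a point at height in $[ns,(n+1)s)$, for $n\ge1$, to a tile of its ancestor in $L_n$. Send a point at height less than $s$ to the image of its projection to the parent copy of $T$.

This map is uniformly coarsely Lipschitz on each tree. By the preceding paragraph, its values on the two sides of each strip are uniformly close, so it extends over the strips. Since $\pi\psi$ is close to the identity, $\psi$ is a quasi-isometric embedding.
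\end{proof}

\subsection{Realizing the Tiles}

\begin{lemma}\label{lem:real}
Suppose $S$ embeds in $Z$. For large $s$, there are constants $c,\kappa'>0$ and an assignment of a compact set $V\subset Z$ to each tile, with its terminals as marked points, such that:
\begin{enumerate}
\item Unless $V$ is the root, all descendants of $V$ lie in $V^{\kappa'}$. For siblings $V$ and $W$, the sets $V^{\kappa'}$ and $W^{\kappa'}$ are $c$--separated.
\item Distinct terminals of the children of $V$ are at least $c\diam V$ apart.
\item Diameters do not increase from parent to child, and they at least halve every two generations.
\item Tiles adjacent in $\mathcal G$ have uniformly comparable diameters.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\phi$ from Proposition \ref{prop:self}. Put $\kappa'=\frac14\min\{c_1,1/\lambda_0\}$ and $\kappa=\kappa'/\lambda_0$. Take $\tau$, $\delta_0$, and $C_1$ from Proposition \ref{prop:sub}. None of these depends on $s$.

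Realize the skeleton tiles and initial arc tiles of the root copy by $\phi$. Whenever a bead tile has been realized as $g\phi(S\setminus\ell)$, realize the skeleton tiles and initial arc tiles of its copy by $g\phi$. Initial arcs are $\lambda_0$--quasi-arcs, so they are $\tau$--admissible.

Realize the children of each arc tile by Proposition \ref{prop:sub}, with the number, types, and directions of the beads dictated by the tree of tiles. Prescribe the diameter of the end child at a terminal $t$ as follows:
\begin{itemize}
\item If $t$ is a midpoint, use $(\delta_0/2)^j$ times the diameter of the initial arc from which the child descends, where $j$ is the number of generations between them.
\item If $t$ is a terminal of a bead, use the diameter of the skeleton tile with terminal $t$ in the same generation as the child. This tile was realized together with the bead.
\end{itemize}

In the first case the required $\delta$ lies in $[\delta_0/4,\delta_0]$. In the second case, Corollary \ref{cor:unif} and Proposition \ref{prop:sub}(4) give $C^{-s}\le\delta\le C\theta^s$, with $C$ independent of $s$. The number of beads is at least $3^{m-1}-1$, which grows exponentially in $s$, while $\log(1/\delta)$ grows at most linearly. So the hypotheses of Proposition \ref{prop:sub} hold at every step once $s$ is large. Fix such an $s$.

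By \eqref{eq:bt}, an initial arc $\alpha$ inside a non-root skeleton tile $V$ satisfies $\alpha^\kappa\subset V^{\kappa'}$. Together with Proposition \ref{prop:sub}(3), this shows by induction that the descendants of an arc $\alpha$ lie in $\alpha^\kappa$, and that those of a skeleton tile $V$ lie in $V^{\kappa'}$. Siblings are $4\kappa'$--separated, by \eqref{eq:bt} or Proposition \ref{prop:sub}(2). This proves (1).

Condition (2) follows from Proposition \ref{prop:sub}(5) for arc tiles, and from the finiteness of the set of models for skeleton tiles. Condition (3) follows from Proposition \ref{prop:sub}(4) and Corollary \ref{cor:unif}.

Every tile but the root has at least two terminals, so (2) makes parents comparable with their children. The prescribed diameters keep the two tiles at each terminal comparable in all later generations. This proves (4).
\end{proof}

\begin{lemma}\label{lem:qi}
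If $S$ embeds in $Z$ then, for large $s$, $\mathcal G$ embeds quasi-isometrically in $G$.
\end{lemma}
\begin{proof}
By \cite{BS}, $G$ is quasi-isometric to $Z\times(0,\diam Z]$ with the metric
\[\bigl((y,r),(y',r')\bigr)\longmapsto2\log\frac{d(y,y')+\max\{r,r'\}}{\sqrt{rr'}}.\]
Send a tile $V$ to $(y_V,\diam V)$, for any $y_V\in V$. This map is Lipschitz, by Lemma \ref{lem:real}.

For the lower bound, take tiles $V$ and $V'$ with points $y$ and $y'$, and put
\[\Delta=d(y,y')+\max\{\diam V,\diam V'\}.\]
Count a tile among its own ancestors, and write $\lesssim$ for inequality up to a uniform factor. By Lemma \ref{lem:real}(3), it suffices to find equal or adjacent ancestors of $V$ and $V'$ with diameters $\lesssim\Delta$.

Let $U$ be the last common ancestor. If $U$ is $V$ or $V'$ then we are done. Otherwise $V$ and $V'$ descend from different children of $U$. By Lemma \ref{lem:real}(1), these children have terminals $t$ and $t'$ with $d(y,t),d(y',t')\lesssim\Delta$. If $t\ne t'$ then $\diam U\lesssim d(t,t')\lesssim\Delta$, and again we are done.

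Suppose $t=t'$. Let $W$ and $W'$ be the last ancestors of $V$ and $V'$ that have $t$ as a terminal. Assume the generation of $W$ is at most that of $W'$. Then $W$ is adjacent to an ancestor of $V'$, so it is enough to show that $\diam W\lesssim\Delta$.

This is clear if $W=V$. If not, $V$ descends from a child of $W$ that does not have the terminal $t$. The point $t$ lies in a sibling of that child, so the child has a terminal $t_1$ with $d(y,t_1)\lesssim d(y,t)$. Therefore $\diam W\lesssim d(t,t_1)\lesssim\Delta$.
\end{proof}

\subsection{The Embedding Theorem}

\begin{theorem}[Embedding Theorem]\label{thm:main}
Let $\w$ be rigid and let $G$ be any hyperbolic group. The following are equivalent:
\begin{enumerate}
\item $M_{\w}$ embeds quasi-isometrically in $G$.
\item $\bd M_{\w}$ embeds topologically in $\bd G$.
\item $S_{\w}$ embeds topologically in $\bd G$.
\end{enumerate}
\end{theorem}
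\begin{proof}
A quasi-isometric embedding induces an embedding of boundaries, so (1) implies (2).

To see that (2) implies (3), we embed $S$ in $\bd M_{\w}$. The root copy of $T$ is quasiconvex in $\mathcal X$. For each of its lines $\ell$, take the limit set of the part of $\mathcal X$ behind $\ell$ and remove $\ell^\pm$. The resulting sets $O_\ell$ are non-empty, open, and disjoint from each other and from $\bd T$. Their diameters tend to zero, and the frontier of $O_\ell$ lies in $\{\ell^\pm\}$.

Since $\bd M_{\w}$ has no cut points, Theorem \ref{thm:menger} gives two disjoint arcs from a given arc in $O_\ell$ to $\bd T$. So there is an arc from $\ell^-$ to $\ell^+$ through $O_\ell$. These arcs,  together with $\bd T$, form a copy of $S$.

Assume (3). Since $S$ is connected, it lies in the limit set of a one-ended vertex group of a maximal splitting of $G$ over finite subgroups. That group is quasiconvex, so we may assume $G$ is one-ended. Now (1) follows from Lemmas \ref{lem:graph} and \ref{lem:qi}.
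\end{proof}

\begin{corollary}
Let $\w$ be rigid. If $\bd G$ contains a Menger curve then $M_{\w}$ embeds quasi-isometrically in $G$. If $\bd G$ is a Sierpi\'nski carpet or a 2--sphere, then $M_{\w}$ embeds quasi-isometrically in $G$ if and only if $\w$ is virtually geometric.
\end{corollary}
\begin{proof}
The skeleton is one-dimensional, so it embeds in the Menger curve. It embeds in the carpet if and only if it is planar.

If $S$ is planar, then collapsing its arcs and applying Moore's Decomposition Theorem shows that $\D$ is planar. So $\w$ is virtually geometric \cite{Cas}. Conversely, a virtually geometric rigid multiword is geometric \cite{Cas}. Then $S$ appears in the sphere bounding the compactified universal cover of the handlebody, as the ends together with the lifts of the curves.
\end{proof}

\section{Non-planar Boundaries}\label{sec:planar}

In this section $\w=\{b^2a^2c^2abc\}$. Each ordered pair of generators occurs exactly once in the cyclic word, so the Whitehead graph is $K_{3,3}$.

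\begin{lemma}\label{lem:manning}
The word $\w$ is rigid, and $S$ contains a copy of $K_{3,3}$.
\end{lemma}
\begin{proof}
Whitehead graphs over finite subtrees are obtained by splicing copies of $K_{3,3}$, so they are 3--edge-connected \cite{Man}. This gives conclusion (1) of Lemma \ref{lem:rigid}.

The graph $K_{3,3}$ remains connected when two vertices are deleted. Also, of the three lines through an interior edge of a segment, at least one leaves the segment at both ends of that edge. These two facts give conclusion (2).

As in Lemma \ref{lem:points}, a disconnection of $\D$ by at most two points would now give a proper, non-empty clopen $U$ with $|\delta U|\le2$. So $\w$ is rigid.

The six sets $S(e)$ at the identity are disjoint Peano continua, joined by nine arcs in the pattern of $K_{3,3}$. This gives the second statement.
\end{proof}

Call $V\subset Z$ \emph{inseparable} if, for every set $X$ of at most two points, $V\setminus X$ lies in one component of $Z\setminus X$. The vertex set $V$ of an embedded $K_{3,3}$ or $K_5$ is inseparable.

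Suppose one of these vertices is $g^+$, for a loxodromic $g$. Let $E_g$ be the component of $Z\setminus\{g^\pm\}$ that contains $V\setminus\{g^\pm\}$. An edge that approaches $g^+$ through a different component must contain $g^-$. Hence:
\begin{equation}\label{eq:legs}
\text{all but at most one of the edges at $g^+$ approach it through $E_g$.}
\end{equation}

\begin{lemma}\label{lem:K33}
If $Z$ is non-planar then it contains a copy $\Gamma$ of $K_{3,3}$ in which every vertex is the attracting point of a loxodromic element.
\end{lemma}
\begin{proof}
By Claytor's theorem \cite{Cla}, a Peano continuum without cut points that does not embed in the sphere contains $K_{3,3}$ or $K_5$. The last statement of Lemma \ref{lem:link} lets us move any vertex to an attracting point, by a change in an arbitrarily small neighborhood.

In the case of $K_5$, move one vertex in this way. By \eqref{eq:legs}, a small girdle at that vertex meets at least two of its edges. So the girdle contains an arc that joins the interiors of two adjacent edges and otherwise misses the graph. The union of $K_5$ with such an arc contains $K_{3,3}$.

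Now move each vertex of the $K_{3,3}$.
\end{proof}

\begin{proposition}\label{prop:splice}
Let $u$ be a vertex of $\Gamma$, and let $O$ be a neighborhood of $u$. Within $O$, an open tripod about $u$ can be replaced by a translate of $\Gamma$ with an open tripod about one vertex removed, attached by three disjoint arcs.
\end{proposition}
\begin{proof}
Write $u=g^+$. There are two other vertices not adjacent to $u$, so we can choose one of them, $u'=g'^+$, different from $g^-$. Replace $g$ and $g'$ by powers that preserve $E_g$ and $E_{g'}$. The group $H=\langle g,g'\rangle$ is non-elementary.

\begin{claim}
The set $\Lambda=HV$ is inseparable.
\end{claim}
It suffices to show that $V\cup gV$ is inseparable, and likewise for $g'$. If $u\notin X$ then $V\setminus X$ and $gV\setminus X$ share the point $u$. Suppose $X=\{u,z\}$. By \eqref{eq:legs}, each of $\Gamma$ and $g\Gamma$ has an edge that approaches $u$ through $E_g$ and misses $z$. A small girdle that misses $z$ joins these two edges. This proves the claim.

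Choose a small tripod $\beta\subset\Gamma\cap O$ about $u$ that misses $g^-$, with set of ends $P$. Choose a compact neighborhood $N\subset O$ of $u$ such that $g^-\notin N$ and $(\Gamma,\beta,N)$ is a port.

\begin{claim}
There is an open set $O_u\ni u$ such that, whenever $|X|\le2$, every $y\in(\Lambda\cap O_u)\setminus X$ is joined to $P$ in $(\beta\cup N)\setminus X$.
\end{claim}
Take two girdles $(O_j,A_j)$ for $E_g$ in $\inte N$, with $A_1\cap A_2=\emptyset$. Two legs of $\beta$ lie in $E_g$, apart from the point $u$. Each has a compact subarc $\beta_i$ that starts in $P$, misses $u$, and meets both $A_j$. Let $O_u\subset O_1\cap O_2$ be a connected open neighborhood of $u$ that misses the $A_j$ and the $\beta_i$.

If $u\notin X$ then some leg joins $u$ to $P$ while avoiding $X$. This settles the case $X\cap O_u=\emptyset$.

Otherwise at most one point of $X$ lies outside $O_u$, so $X$ misses some $A_j$ and some $\beta_i$. By the first claim, there is a path in $Z\setminus X$ from $y$ to another vertex of $\Gamma$. Before it leaves $\overline O_j$, it reaches either $u$ or $A_j$. In both cases we can continue to $P$. This proves the claim.

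Construct a port and an open set $O_{u'}$ at $u'$ in the same way, disjoint from those at $u$. Choose a loxodromic $h\in H$ with $h^+\in O_u$ and $h^-\in O_{u'}$. Both fixed points are limits of points of $\Lambda$, so both are accessible.

Each end of either tripod is joined to a vertex of $\Gamma$ by a subarc of an edge that misses $h^\pm$. Since $V$ is inseparable, all six ends lie in one component of $Z\setminus\{h^\pm\}$. Now apply Lemma \ref{lem:splice}.
\end{proof}

\begin{theorem}[Kuratowski Theorem for Hyperbolic Groups]\label{thm:kur}
Let $G$ be a one-ended hyperbolic group. Then $\bd G$ embeds in the 2--sphere if and only if
\[M=\langle a,b,c,x,y\mid b^2a^2c^2abc=[x,y]\rangle\]
does not embed quasi-isometrically in $G$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:manning} and Theorem \ref{thm:main}, it suffices to embed $S$ in $Z$ when $Z$ is non-planar.

Start with the graph $\Gamma$ of Lemma \ref{lem:K33}, identified with the Whitehead graph at the identity. Apply Proposition \ref{prop:splice} at every vertex. Near each new vertex the resulting graph is a translate of $\Gamma$, so the process can be repeated indefinitely.

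Automorphisms of $K_{3,3}$ are transitive on vertices, and a vertex stabilizer induces every permutation of the three edges at that vertex. So however the arcs attach, each replacement realizes the splicing dictated by the line pattern. The successive graphs are therefore the Whitehead graphs over balls in $T$, with vertices indexed by the outward edges of a given depth.

Perform the replacement at $e$ inside a compact neighborhood $R_e$ of its vertex. Choose these sets to be disjoint at each depth, to lie in the interiors of their predecessors, to miss everything outside the three edges at that vertex, and to have diameters tending to zero.

Map each line of $S$ to the union of the arcs that correspond to it. Map $\xi\in\bd T$ to the intersection of the sets $R_e$ along its ray. This is a continuous injection of the compact space $S$, hence an embedding.
\end{proof}

\begin{corollary}\label{cor:klein}
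Let $G$ be a one-ended hyperbolic group that either acts geometrically on a CAT(0) cube complex or has no element of order two. Then $G$ is virtually a convex cocompact Kleinian group if and only if $M$ does not embed quasi-isometrically in $G$.
\end{corollary}
\begin{proof}
Convex cocompact Kleinian groups have planar boundary. Ha\"issinsky \cite{Hai} proved the converse, up to finite index, for cubulated hyperbolic groups. He also showed, using \cite{KK}, that for groups with no element of order two the converse follows from Cannon's Conjecture. That conjecture is proved in the recent preprint \cite{OAI}, which we use only for this case. Now apply Theorem \ref{thm:kur}.
\end{proof}

\end{document}
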